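\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\def\E{\mathcal E}\def\F{\mathcal F}\def\G{\mathcal G}\def\I{\mathcal I}
\def\K{\mathcal K}\def\O{\mathcal O}\def\P{\mathcal P}\def\V{\mathcal V}
\def\m{\mathfrak m}\def\n{\mathfrak n}\def\p{\mathfrak p}\def\q{\mathfrak q}
\def\t{\mathfrak t}\def\e{\mathsf e}\def\D{\mathsf D}
\def\Crep{\mathsf{Crep}_1}
\DeclareMathOperator{\add}{\mathsf{add}}\DeclareMathOperator{\per}{\mathsf{per}}
\DeclareMathOperator{\refl}{\mathsf{ref}}\DeclareMathOperator{\md}{\mathsf{mod}}
\DeclareMathOperator{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Bl}{Bl}\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\depth}{depth}\DeclareMathOperator{\rk}{rk}
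\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tilt}{tilt}\DeclareMathOperator{\ptilt}{ptilt}
\DeclareMathOperator{\modif}{modif}\DeclareMathOperator{\MM}{MM}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{IntroThm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}

\title[Modifying modules on compound Du Val singularities]
{Modifying modules on compound Du Val singularities of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $R$ be a complete local ring of dimension $d$ in which some regular
sequence cuts out a rational double point. The Dynkin type, the characteristic
and the residue field are arbitrary. We prove that $\Hom_R(M,N)$ has depth at
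least $d-1$ for all nonzero modifying modules $M,N$. We show that Tomonaga's
Auslander--McKay embedding is an equivalence for $R$, and we classify the
modifying modules by the lattice points of a polyhedral cone.

On any maximal crepant model, reflexive pushforward maps the tilting bundles
onto the maximal modifying modules. Its fibres are torsors under a product of
affine Weyl groups, one for each singular point of codimension two. All maximal
models and maximal modification algebras are derived equivalent, and $R$ has a
noncommutative crepant resolution exactly when it has a projective crepant
resolution.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Over a rational double point, reflexive generators and crepant partial
resolutions determine each other. We extend this correspondence to deformations
of rational double points of every dimension and characteristic, and use it to
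classify all modifying modules on them.

The surface case goes back to Artin--Verdier \cite{AV}. Van den Bergh attached
tilting bundles to contractions with one-dimensional fibres \cite{VdBb} and
introduced noncommutative crepant resolutions (NCCRs). He conjectured that all
crepant resolutions of a Gorenstein singularity, commutative or not, are derived
equivalent \cite[Conjecture 4.6]{VdBa}. Iyama--Wemyss introduced modifying
modules and proved the derived equivalence of maximal modification algebras in
dimension three \cite{IW}. For complex compound Du Val threefolds, Wemyss matched
minimal models with maximal modifying generators \cite{Wem}, and Iyama--Wemyss
embedded the set of maximal modifying modules in a set of affine chambers,
bijectively in the isolated case \cite[Theorem 0.13]{IWTC}.

Two recent papers go beyond dimension three. Tomonaga \cite{Tom} embeds crepant
models with one-dimensional fibres into modifying generators over any normal
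Gorenstein complete local domain. For the type $A$ hypersurfaces $uv=f$, he
proves that this embedding is an equivalence, and describes all modifying
modules through the tilting bundles on one model. Enomoto \cite{Eno} transfers
the three-dimensional theory to rings with a three-dimensional isolated section,
provided that some maximal modifying module remains maximal on that section. We
treat all Dynkin types, with no condition on the three-dimensional sections.

Let $(R,\m,k)$ be a normal Gorenstein complete local domain of dimension
$d\ge2$, and put $X:=\Spec R$. A \emph{Du Val ring} is an excellent
two-dimensional normal Gorenstein local domain with a rational singularity;
regular rings are included. We call $R$ \emph{compound Du Val} (cDV) if there is
a regular sequence such that
\begin{equation}\label{eq:cdv}
R_0:=R/\t\ \text{ is Du Val},\qquad \t=(t_1,\ldots,t_{d-2});
\end{equation}
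compare \cite[Definition 8.1]{dFW}. The ring need not contain a field, and $k$
may be imperfect. All the rings $S[[u,v]]/(uv-f)$ of \cite{Tom} are cDV.

A reflexive module $M$ is \emph{modifying} if $\End_R(M)$ is maximal
Cohen--Macaulay. It is \emph{maximal modifying} (MM) if, in addition,
$N\in\add M$ whenever $M\oplus N$ is modifying; then $\End_R(M)$ is a
\emph{maximal modification algebra} (MMA). Part \ref{part:depth} proves the
following estimate.

\begin{IntroThm}[Depth of Hom modules]\label{intro:depth}
If $R$ is cDV and $M,N$ are nonzero modifying modules, then
\[
\depth_R\Hom_R(M,N)\ge d-1.
\]
\end{IntroThm}

The bound is automatic for $d\le3$, and it is attained for every $d\ge3$
(Example \ref{ex:sharp}). Depth conditions of this kind were proposed in
\cite{IW13} as a route to derived equivalences. The essential case is $d=4$. We
blow up the surface $\Spec R_0$, show that the Hom module is generically
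constant along the resulting $\mathbb P^1$, and descend on the length of its
second local cohomology.

Part \ref{part:models} concerns the geometry. As in \cite{Tom}, let $\Crep(R)$
be the category of normal integral projective birational models
$\pi\colon Y\to X$ with $\pi^!\O_X\cong\O_Y$ and fibres of dimension at most
one. Each model has a unique basic globally generated tilting bundle $\P_Y$
containing $\O_Y$. Let $\mathsf{ModGen}(R)$ be the poset of basic modifying
generators. A model $Y$ is \emph{maximal} if every morphism $Y'\to Y$ in
$\Crep(R)$ is an isomorphism.

\begin{IntroThm}[Auslander--McKay correspondence]\label{intro:am}
If $R$ is cDV, the functor
\[
\Crep(R)^{\mathrm{op}}\longrightarrow\mathsf{ModGen}(R),\qquad
Y\longmapsto M_Y:=\pi_*\P_Y,
\]
is an equivalence, with inverse $M\mapsto\Bl_MX$. The bound on the fibres
follows from the other conditions defining $\Crep(R)$. Every model is dominated
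by a maximal one, and maximal models are locally factorial and regular in
codimension two.
\end{IntroThm}

Fix a maximal model $Y$ and put $\Psi(U):=(\pi_*U)^{**}$. Let
$\p_1,\ldots,\p_s$ be the singular primes of $R$ of height two. The base change
$Y_j$ of $Y$ to $\widehat{R_{\p_j}}$ is the minimal resolution of a rational
double point. Let $\D\subseteq K_0(\per Y)_{\mathbb R}$ consist of the classes of
positive rank whose restriction to each $Y_j$ lies in the cone spanned by the
summands of $\P_{Y_j}$. For a modifying module $N$, put
\[
N^\dagger:=\pi^*N/\text{torsion},\qquad
\ind N:=(\rk N,\det N^\dagger)\in\mathbb Z\oplus\Pic Y=K_0(\per Y).
\]
We write $\ptilt Y$, $\tilt Y$, $\modif R$ and $\MM R$ for the isomorphism
classes of basic pretilting bundles, tilting bundles, modifying modules and MM
modules.

\begin{IntroThm}[Classification on a fixed model]\label{intro:class}
Let $R$ be cDV and let $Y$ be maximal.
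\begin{enumerate}
\item The map $\ind$ is a bijection from the isomorphism classes of nonzero
modifying modules, basic or not, onto $K_0(\per Y)\cap\D$.
\item A product $\Gamma=W_1\times\cdots\times W_s$ of irreducible affine Weyl
groups acts on the tilting fan of $Y$, and $\Psi$ induces bijections
\[
\ptilt Y/\Gamma\xrightarrow{\ \sim\ }\modif R,\qquad
\tilt Y/\Gamma\xrightarrow{\ \sim\ }\MM R.
\]
The action on $\tilt Y$ is free. The rank of $W_j$ is the number of exceptional
curves of $Y_j$.
\item The map $\Psi$ takes irreducible mutation of tilting bundles to both left
and right mutation of modules. The mutation graph of $\MM R$ is connected.
\end{enumerate}
\end{IntroThm}

If $R$ is regular in codimension two, (1) says that every positive rank and every
determinant in $\Cl R$ are realized by exactly one modifying module. For $k$
algebraically closed, $\tilt Y$ is the set of chambers of a restricted affine
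Tits cone (Remark \ref{rem:chambers}).

\begin{IntroThm}[Derived equivalences and NCCRs]\label{intro:derived}
If $R$ is cDV, then all its maximal models and MMAs are derived equivalent. The
ring $R$ has an NCCR if and only if $X$ has a projective crepant resolution. In
that case the NCCRs are the MMAs, and the projective crepant resolutions are the
maximal models.
\end{IntroThm}

Thus Van den Bergh's conjecture holds for cDV rings of any dimension, for NCCRs
and projective crepant resolutions. For $uv=f$, the equivalence, the orbit
description and the derived equivalences are Theorems 8.10, 9.5 and Corollary 9.3
of \cite{Tom}. For cDV threefolds over an algebraically closed field of
characteristic zero, \cite[Corollary 5.10]{Tom} proves that $\Psi$ is surjective,
and bijective in the isolated case. Theorem \ref{intro:class} also determines its
fibres in the non-isolated case. The setting of \cite{Eno} includes rings that
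are not cDV, so its results and ours overlap without either containing the other.

We do not determine the image of the embedding for rings that are not cDV, where
it can be proper (Example \ref{ex:sharp}). Nor do we decide whether the existence
of a regular model in $\Crep(R)$ forces $R$ to be cDV when $d\ge4$.

\subsection*{Conventions}
Modules are finitely generated, CM means maximal Cohen--Macaulay, and $M^*$ is
the dual into the base ring. For a local ring $A$, we write $A(v)$ for the
localization of $A[v]$ at $\m_AA[v]$, and similarly for several variables. Over a
normal Gorenstein local domain $A$, not necessarily complete, we use three
standard facts about reflexive modules.
\begin{itemize}
\item The trace pairing gives $\Hom(M,N)^*\cong\Hom(N,M)$. Hence one of these
Hom modules is CM if the other is.
\item For $M\ne0$, the functor $\Hom(M,-)$ is an equivalence from $\refl A$ to
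the category of $\End(M)$-modules that are reflexive over $A$
\cite[Proposition 2.4]{IR}.
\item Modifying modules are locally free on the regular locus
\cite[Theorem 4.4]{AG}.
\end{itemize}

\part{Hom modules over compound Du Val rings}\label{part:depth}

\section{Crepant models and surface sections}

\subsection{Tilting bundles}
We recall the results of \cite{Tom} that we need; the numbers refer to that
paper. They hold for $Y\in\Crep(R)$ over any normal Gorenstein complete local
domain $R$.
\begin{enumerate}
\item[(T1)] One has $\mathbb R\pi_*\O_Y=\O_X$. The category $\add\P_Y$ consists
of the globally generated bundles $\V$ with $H^1(\V^\vee)=0$. Such a bundle
satisfies $\add\V=\add\P_Y$ exactly when $\O_Y\in\add\V$ and $\det\V$ is ample.
The functor $Y\mapsto M_Y$ is fully faithful, $Y\cong\Bl_{M_Y}X$ with strict
transform $\P_Y$, and every summand of $M_Y$ containing $R$ is of the form $M_Z$
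(Propositions 1.14, 5.4, 6.2 and Theorem 6.3).
\item[(T2)] If $U$ is pretilting, then $\Psi(U)$ is modifying and
$\Psi\colon\add U\to\add\Psi(U)$ is a rank-preserving equivalence (Lemma 5.6).
\item[(T3)] Rank and determinant identify $K_0(\per Y)$ with
$\mathbb Z\oplus\Pic Y$. The summands of a basic tilting bundle form a basis.
Every basic pretilting bundle is a summand of a basic tilting bundle, and a
pretilting bundle is determined by its class. The cones $C(U)$ spanned by the
summands of pretilting bundles $U$ form a simplicial fan (Proposition 2.1, Lemma
2.2, Theorem 2.17, Corollaries 2.6 and 2.20).
\item[(T4)] A nonzero basic pretilting bundle $U$ lacking one summand has exactly
two tilting completions $U\oplus V_\pm$. They are linked by an exact sequence
$0\to V_+\to U_0\to V_-\to0$ of minimal $(\add U)$-approximations. If the ranks
of the indecomposable pretilting bundles are bounded, then the fan covers all
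classes of positive rank, and $\tilt Y$ is connected under mutation (Theorems
2.24, 3.1 and Corollary 3.4).
\item[(T5)] A tilting bundle $\E$ gives $D^b(\Coh Y)\simeq D^b(\md\End\E)$, with
finite-length modules corresponding to complexes supported on the closed fibre.
The algebra $\End\E$ has finite global dimension exactly when $Y$ is regular
(Lemmas 1.6 and 1.15).
\end{enumerate}

\subsection{Restriction of modifying modules}
The next lemma is a form of hyperplane reduction; compare \cite[Lemma 7.8]{Tom}
and \cite{Eno}.

\begin{Lem}[Restriction]\label{lem:restrict}
Let $A$ be a normal Gorenstein local domain, and let $0\ne t\in\m_A$ be such that
$\bar A:=A/tA$ is a normal domain. For $M\in\refl A$, let $\bar M$ be the
reflexive hull of $M/tM$ over $\bar A$. Then $\rk\bar M=\rk M$. If $M,N$ are
reflexive and $\Hom(M,N)$ is CM, then
\[
\Hom_A(M,N)\otimes_A\bar A\xrightarrow{\ \sim\ }\Hom_{\bar A}(\bar M,\bar N).
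\]
\end{Lem}
\begin{proof}
At a prime of height at most two containing $t$, the ring $\bar A$ is regular.
Hence $A$ is regular there, and $M,N$ are free there. This gives the rank and
shows that the displayed map is bijective in codimension one. Both sides are
reflexive over $\bar A$.
\end{proof}

Suppose that $R$ is cDV. Each ring $R/(t_1,\ldots,t_i)$ is a normal Gorenstein
domain. Iterating the lemma attaches to a modifying module $N$ a reflexive
$R_0$-module $N_0$ of the same rank, with
\begin{equation}\label{eq:end}
\End_R(N)\otimes_RR_0\cong\End_{R_0}(N_0).
\end{equation}
Since idempotents and units lift, $N$ is basic or indecomposable exactly when
$N_0$ is, and they have the same number of summands.

\begin{Lem}[Surfaces, cf.\ \cite{AV}]\label{lem:surface}
Let $S$ be a complete Du Val ring with minimal resolution $\widetilde X$. Then
$\refl S=\add M_{\widetilde X}$. Hence every basic reflexive generator is $M_Z$
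for some $Z\in\Crep(S)$.
\end{Lem}
\begin{proof}
The minimal resolution is crepant. For $N\in\refl S$, let $\V$ be the reflexive
hull of $N^\dagger$. It is a bundle, and $\V/N^\dagger$ has finite length. Global
generation gives $H^1(N^\dagger)=0$, and reflexivity of $N$ gives
$H^0(N^\dagger)=H^0(\V)=N$. Thus $\V=N^\dagger$. By duality,
$\mathbb R\Gamma(\V^\vee)=\mathbb R\!\Hom_S(N,S)=N^*$. Now apply (T1).
\end{proof}

\begin{Cor}[Finiteness]\label{cor:finite}
Let $R$ be cDV. The number of summands of a basic modifying module is bounded.
For $Y\in\Crep(R)$, every $\theta\in K_0(\per Y)$ of positive rank is the class
of a unique pretilting bundle $U_\theta$, and $\tilt Y$ is connected under
mutation.
\end{Cor}
\begin{proof}
There are finitely many indecomposable reflexive $R_0$-modules. By
\eqref{eq:end}, this bounds both the number of summands and the ranks of the
indecomposable modifying modules. Apply (T2)--(T4).
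\end{proof}

\subsection{Generic sections}
The following lemma lets us work over an arbitrary residue field. It adapts
Reid's argument on general sections of canonical threefolds \cite{Rei}, using the
case distinction of \cite[\S24]{Lip69}.

\begin{Lem}\label{lem:generic}
Let $S$ be a complete Du Val ring, and let $A$ be the localization of $S[u]$ at a
maximal ideal over $\m_S$. If $a_1,\ldots,a_m$ generate $\m_A$, then
\[
T:=A(v_1,\ldots,v_m)/(\textstyle\sum_iv_ia_i)
\]
is a Du Val ring.
\end{Lem}
\begin{proof}
We may assume that $S$ is singular. Then $S$, $A$ and $T$ are hypersurfaces of
multiplicity two. Let $X'$ and $T'$ be the blowups of the closed points of $A$
and $T$, and let $E\subset X'$ be the exceptional quadric. The linear form
$\sum v_ia_i$ cuts out a vector bundle in $X'\times\mathbb A^m$, and $T'$ is a
localization of it. Thus $T'$ is essentially smooth over $X'$, its exceptional
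conic is essentially smooth over $E$, and $T$ is normal.

The blowup of a two-dimensional double point is crepant and has no higher
cohomology. By Lipman's resolution theorem \cite{Lip78}, a normal double point is
therefore rational if all its iterated blowups at singular points are normal.

\emph{Reduced tangent conic.}
Suppose that a normal surface double point has a reduced projectivized tangent
cone $C$. Its blowup is normal, and can be singular only at a singular point $p$
of $C$. The normalization $\widetilde C$ satisfies
\[
1+\deg p\le\chi(\O_{\widetilde C})\le h^0(\O_{\widetilde C})\le\deg C=2.
\]
So $p$ is a rational point, and $C$ is defined by a reduced binary form. The
tangent conic of the blowup at $p$ restricts to this form, hence is reduced. Such
double points are therefore rational. In particular, $T$ is rational if $E$ is
reduced.

\emph{Nonreduced tangent cone.}
Consider a normal double point of dimension two or three with equation
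$f\equiv\lambda x^2\bmod\n^3$, where $\n$ is the maximal ideal of the regular
ambient ring and $\lambda$ is a unit. Let $g$ be the cubic form induced by
$f-\lambda x^2$ on the hyperplane $x=0$. If $z$ is a local equation of the
exceptional divisor, the blowup has an equation
$\lambda x^2+zg+xz\phi+z^2\psi$, in which $x$ now stands for $x/z$.

If $g=0$, the blowup is singular at the generic point of the exceptional divisor,
and $x/z$ is integral there. Blowing up that point subtracts
$\operatorname{div}z$ from the canonical divisor, and normalizing can only lower
it. Hence
\begin{equation}\label{eq:bad}
\text{some divisorial valuation $v$ centred there has discrepancy}\ \le-v(z)
\end{equation}
over the blowup. If $g\ne0$, the blowup is normal. Its singular points of
codimension two on the exceptional divisor are the generic points of the
components of $\{g=0\}$. At a component of multiplicity $e\le3$, the equation is
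\[
\lambda x^2+\mu zy^e+xz\phi+z^2\psi,
\]
with regular parameters $x,y,z$ and units $\lambda,\mu$. Call this \emph{type
$e$}.

Type $1$ has a reduced tangent conic. In types $2$ and $3$, either the conic is
reduced, or a change $x\mapsto x+\gamma z$ achieves $\phi,\psi\in\n$. Assume the
latter, and let $\psi_1$ be the linear part of $\psi$ modulo $x$. In type $2$,
the cubic $z(\mu y^2+z\psi_1)$ has $z$ as a simple factor, so the blowup has only
singular points of type at most $2$. Hence types $1$ and $2$ are rational. In
type $3$, the cubic is $z^2\psi_1$. If $\psi_1\notin(z)$, we again obtain types
at most $2$. If $\psi_1$ is a nonzero multiple of $z$, the only singular point
is the origin of the $y$-chart. There the equation is
$\lambda x^2+\mu zy^2+xz\phi+z^2\psi$, of type $2$. Thus type $3$ is rational
unless its cubic vanishes.

\emph{Conclusion.}
Assume that $E$ is nonreduced. The minimal resolution of $S$ induces a crepant
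resolution of $A$ with one-dimensional closed fibre. Every divisor over the
closed point of $A$ therefore has positive discrepancy. Since $K_{X'}=E$,
statement \eqref{eq:bad} shows that the cubic of $A$ is nonzero. It also excludes
a point of type $3$ on $X'$ with zero cubic: at the generic point of the next
exceptional line, the equation of $E$ generates the exceptional ideal. Hence $X'$
is normal, with rational singularities at its points of codimension two on $E$.
So $T'$ has rational singularities, and $T$ is rational.
\end{proof}

\section{Two-term presentations}

Throughout this section, $A$ is a normal Gorenstein local domain.

\subsection{Rigid morphisms}
For a morphism of $A$-modules $\iota\colon K\to P$, put
\[
\e(\iota):=\Cok\bigl(\End K\oplus\End P\longrightarrow\Hom(K,P)\bigr),\qquad
(\alpha,\beta)\longmapsto\iota\alpha-\beta\iota.
\]
This is the group of homotopy classes of maps from the two-term complex $\iota$
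to its shift. We call $\iota$ \emph{rigid} if $\e(\iota)=0$. The next proof is
the usual open-orbit argument; compare \cite{DK,DIJ}.

\begin{Lem}\label{lem:orbit}
Two rigid morphisms $\iota,\iota'\colon K\to P$ differ by automorphisms of $K$
and $P$.
\end{Lem}
\begin{proof}
Let $\kappa$ be the residue field. The unit group of
$(\End K\oplus\End P)\otimes\bar\kappa$ acts on $\Hom(K,P)\otimes\bar\kappa$. By
rigidity the orbits of $\iota$ and $\iota'$ are open, so they coincide. By the
Noether--Deuring theorem, $\iota$ and $\iota'$ are already conjugate in
$\Hom(K,P)\otimes\kappa$. Consequently the map
$\delta(\alpha,\beta):=\iota'\alpha-\beta\iota$ is surjective modulo $\m_A$, and
the kernel of its reduction contains a unit. By Nakayama's lemma $\delta$ is
surjective, so this unit lifts to a unit in $\ker\delta$.
\end{proof}

\subsection{Admissible modules}
Let $M,N$ be nonzero modifying modules, and put
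\[
\Lambda:=\End M,\qquad F:=\Hom(M,-),\qquad H:=FN.
\]
Let $B\subseteq H$ be a sub-bimodule over $\End N$ and $\Lambda$. A
\emph{presentation} of $B$ is an exact sequence
\[
0\longrightarrow K\xrightarrow{\ \iota\ }P\longrightarrow N,\qquad P\in\add M,
\]
such that $FP\to FN$ has image $B$. Presentations exist, and $K$ is reflexive.
Any two of the complexes $FK\to FP$ are homotopy equivalent, and $F$ is fully
faithful on reflexive modules. Hence $\e(B):=\e(\iota)$ is well defined. It
commutes with flat base change.

\begin{Def}
The module $B$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] each associated prime of $H/B$ is a singular prime of height two;
\item[(b)] $\e(B)$ vanishes at all primes of height at most two.
\end{enumerate}
\end{Def}

An admissible module is torsionfree and has reflexive hull $H$. It is locally
free on the regular locus, and has depth at least two at every prime of height at
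least three. Admissibility is preserved by localization. It is also preserved by
flat local maps between normal Gorenstein local domains, because their fibres are
Cohen--Macaulay and regularity descends.

Theorem \ref{intro:depth} concerns $B=H$. The other admissible modules are needed
for the induction and for singularities in codimension two. Part (3) below
extends the three-dimensional approximation argument of \cite[Section 4]{IW}.

\begin{Prop}[Approximation]\label{prop:approx}
\leavevmode
\begin{enumerate}
\item The module $B=H$ is admissible.
\item For $M=N=A$, every singular prime ideal of height two is admissible.
\item If $B$ is admissible and $\depth B\ge\dim A-1$, then $M\oplus K$ is
modifying and $\iota$ is rigid. The depth condition holds if $\dim A\le3$.
\end{enumerate}
\end{Prop}
\begin{proof}
Assume (a), and consider the complex
\[
\Hom(P,K)\xrightarrow{\ \partial\ }\End K\oplus\End P
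\xrightarrow{\ \partial'\ }\Hom(K,P),
\]
where $\partial h=(h\iota,\iota h)$ and
$\partial'(\alpha,\beta)=\iota\alpha-\beta\iota$. The map $\partial$ is
injective; let $Q$ be its cokernel. The identity
$\tr(h\iota\alpha)-\tr(\iota h\beta)=\tr(h\,\partial'(\alpha,\beta))$ identifies
$\partial'$ with $\partial^*$. Therefore
\begin{equation}\label{eq:embed}
\e(B)\hookrightarrow\Ext^1_A(Q,A).
\end{equation}
The middle cohomology of the complex is $\End_\Lambda B$. This equals
$\End_\Lambda H=\End N$, since $H=B^{**}$ and $B$ is stable under $\End N$. We
obtain exact sequences
\begin{gather}
0\longrightarrow\End K\longrightarrow Q\longrightarrow
\Hom_\Lambda(FP,B)\longrightarrow0,\label{eq:first}\\
0\longrightarrow\End N\longrightarrow Q\longrightarrow\Hom(K,P)
\longrightarrow\e(B)\longrightarrow0,\label{eq:second}
\end{gather}
the first by projecting to the factor $\End P$.

(1) If $\dim A\le2$ and $B=H$, then \eqref{eq:first} makes $Q$ a CM module. Hence
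$\e(B)=0$ by \eqref{eq:embed}.

(2) We may assume that $A$ is singular of dimension two, that $B=\m_A$, and that
$P\to\m_A$ is a minimal free cover. Then $\e(B)$ is the image of
$\Ext^1(\m_A,P)\to\Ext^1(\m_A,\m_A)$. It is generated by the classes of the maps
$a\varphi\colon K\to\m_A$, with $a\in\m_A$ and $\varphi\in K^*$. No syzygy of the
residue field $\kappa$ of a singular local ring has a nonzero free summand
\cite[Corollary 1.3]{Dut}. Thus $\varphi(K)\subseteq\m_A$, and the class of
$a\varphi$ is $a$ times an element of $\Ext^1(\m_A,\m_A)=\Ext^2(\kappa,\m_A)$. It
is therefore zero.

(3) By the depth lemma $FK$ is CM. Hence so are $\Hom(K,M)$, $\Hom(P,K)$ and
$\Hom(K,P)$. Suppose that $\e(B)\ne0$, and localize at a minimal prime of its
support. By (b), the dimension is now at least three, so $\Ext^2(\e(B),A)=0$.
Then \eqref{eq:second} gives $\Ext^1(Q,A)=0$, contradicting \eqref{eq:embed}.
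Thus $\iota$ is rigid. Now \eqref{eq:second} makes $Q$ a CM module, so
$\End K\oplus\End P$ is CM. The last assertion follows from the depth properties
noted above.
\end{proof}

\begin{Lem}[Hyperplane sections]\label{lem:section}
Let $\dim A\ge3$, let $t$ be as in Lemma \ref{lem:restrict}, and let $B$ be
admissible. Then $B/tB$ is contained in an admissible submodule
$\bar B\subseteq\Hom(\bar M,\bar N)$, with equality at all primes of $\bar A$ of
height at most two.
\end{Lem}
\begin{proof}
The module $B$ is free at the primes of height two containing $t$, and has depth
at least two at primes of greater height. Hence $B/tB$ is torsionfree over
$\bar A$, with reflexive hull $\bar H:=\Hom(\bar M,\bar N)$. It is a sub-bimodule
by Lemma \ref{lem:restrict}. Let $\bar B/(B/tB)$ be the largest submodule of
$\bar H/(B/tB)$ supported in codimension at least three. At a regular prime of
$\bar A$, the ring $A$ is regular and $B/tB=\bar H$. This proves (a).

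To prove (b), localize so that $\dim A\le3$. By Proposition
\ref{prop:approx}(3), $M\oplus K$ is modifying and $\iota$ is rigid. Lemma
\ref{lem:restrict} then shows that $\bar K\to\bar P$ is a rigid presentation of
$B/tB$.
\end{proof}

\section{The depth theorem}

\subsection{Constancy along a line}
Finite representation type enters through the following lemma.

\begin{Lem}\label{lem:constant}
Let $S$ be a complete Du Val ring with infinite residue field $\kappa$, and let
$M,N$ be nonzero reflexive $S$-modules. Put $H:=\Hom(M,N)$. Every admissible
$B\subseteq H\otimes_SS(u)$ equals $B_0\otimes_SS(u)$ for a submodule
$B_0\subseteq H$ of finite colength.
\end{Lem}
\begin{proof}
By faithful flatness we may work over the completion $S'$ of $S(u)$. The minimal
resolution $\widetilde X$ of $S$ pulls back to that of $S'$. By (T1) and Lemma
\ref{lem:surface}, $\refl S'=\add(M_{\widetilde X}\otimes S')$. Indecomposable
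$S$-modules stay indecomposable over $S'$, because a finite-dimensional division
algebra over $\kappa$ stays a division algebra over $\kappa(u)$. Hence every
reflexive $S'$-module is extended from $S$.

Thus $B$ has a rigid presentation $\iota'\colon K\otimes S'\to P\otimes S'$ with
$K,P\in\refl S$. By Nakayama's lemma, rigidity is an open condition on the
reduction of a morphism in the affine space $\Hom(K,P)\otimes\kappa$. This open
set has a $\kappa(u)$-point, hence a $\kappa$-point. So there is a rigid
$\iota\colon K\to P$. Lemma \ref{lem:orbit} gives $B\cong B_1\otimes S'$ for the
$\Lambda$-module $B_1:=\Cok\Hom(M,\iota)$.

Any $\Lambda\otimes S'$-linear map $B\to H\otimes S'$ extends to the reflexive
hull. It is therefore given by an endomorphism of $N\otimes S'$, and has image in
$B$. Thus $B$ is the sum of the images of all such maps from $B_1\otimes S'$. By
flat base change, we may take for $B_0$ the sum of the images of all
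$\Lambda$-linear maps $B_1\to H$. Condition (a) gives finite colength.
\end{proof}

\subsection{Proof of the estimate}
By Proposition \ref{prop:approx}(1), the next result contains Theorem
\ref{intro:depth}.

\begin{Thm}\label{thm:depth}
Every admissible module $B$ over a cDV ring $R$ has depth at least $d-1$.
\end{Thm}
\begin{proof}
We may assume that $d\ge4$. For $i\ge4$, local duality and the depth properties
of $B$ show that $\Ext_R^{i-2}(B,R)$ is supported in codimension at least $i$.
Consequently
\[
h(B):=\ell_RH^2_\m(B)<\infty,
\]
and only finitely many primes $\q$ of height at least four satisfy
$\depth B_\q=2$. Also $R$ is regular at the nonmaximal points of
$X_0:=\Spec R_0$, so $M,N$ and $B=H$ are locally free there.

\emph{Dimension four: the blowup.}
Suppose that the theorem fails for $d=4$. Among all four-dimensional cDV rings
and their admissible modules, choose $(R,B)$ with $h(B)>0$ minimal. Replacing $R$
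by the completion of $R(v)$, we may assume that $k$ is infinite. Let
$\sigma\colon X'\to X$ be the blowup of $\t=(t_1,t_2)$, and put
\[
E:=\sigma^{-1}(X_0)=\mathbb P^1_{R_0},\qquad Z:=\sigma^{-1}(\m)=\mathbb P^1_k.
\]
The scheme $X'$ is normal and Gorenstein, and it is regular along $E\setminus Z$.
The curve $Z$ has codimension three, and $\O_E(-E)=\O(1)$.

Pull back $M,N,B$ to $X'\setminus Z$, and let $M',N',B'$ be their direct images
on $X'$. The pullback of a CM module $L$ is CM, being $L[u]/(t_1u-t_2)$ on one
chart and similarly on the other. So $\sigma^*\End M=\mathcal End\,M'$, because
both are reflexive and they agree off $Z$. The same holds for $N$. Hence $M'$ and
$N'$ are locally modifying. The quotient $\mathcal Hom(M',N')/B'$ has no
associated point on $Z$, and all points of codimension at most two lie outside
$Z$. Therefore $B'$ is admissible at every point of $Z$.

Put $H_0:=\Hom(M_0,N_0)$. By Lemma \ref{lem:section}, $B'|_E$ is torsionfree. It
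agrees with $H_0\otimes\O_E$ off $Z$, so it is a subsheaf of $H_0\otimes\O_E$. At
the generic point $\eta$ of $Z$ we have $\O_{E,\eta}=R_0(u)$. Lemmas
\ref{lem:section} and \ref{lem:constant} identify the stalk of $B'|_E$ there with
$B_0\otimes R_0(u)$, for some $B_0\subseteq H_0$ of finite colength. The sheaf
$(H_0/B_0)\otimes\O_E$ has no associated point other than $\eta$. We obtain an
exact sequence
\begin{equation}\label{eq:G}
0\longrightarrow B'|_E\longrightarrow B_0\otimes\O_E\longrightarrow\G
\longrightarrow0,
\end{equation}
with $\G$ supported at finitely many closed points of $Z$.

\emph{Dimension four: the descent.}
Over $X\setminus\{\m\}$, both $\mathbb R\sigma_*B'$ and $\mathbb R\sigma_*B'(E)$
equal $B$. Indeed, near $X_0\setminus\{\m\}$ the module $B$ is locally free, and
$\mathbb R\sigma_*\O_{X'}=\mathbb R\sigma_*\O_{X'}(E)=\O_X$. Since $B'$ has depth
at least two along $Z$, it follows that $\Gamma(B')=\Gamma(B'(E))=B$. For the
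same reason, and because $H^2$ vanishes on $X'$, local cohomology along $Z$ gives
\begin{equation}\label{eq:local}
0\longrightarrow H^1(X',B'(E))\longrightarrow H^2_\m(B)\longrightarrow
H^2_Z(B'(E))\longrightarrow0.
\end{equation}
For a closed point $c\in Z$, the same depth bound makes
$H^2_c(B'(E))\to H^2_Z(B'(E))$ injective. The first term of \eqref{eq:local}
surjects onto $H^1(E,B'(E)|_E)$. This group is $\Gamma(\G(-1))$ by \eqref{eq:G},
since $B_0\otimes\O(-1)$ has no cohomology. Hence
\[
h(B)\ge\ell_R\Gamma(\G)+\ell_RH^2_c(B').
\]

Suppose that $\G_c\ne0$. The middle term of \eqref{eq:G} has depth at least two
at $c$. So $B'|_E$ has depth one there, and $B'_c$ has depth two. Thus
$0<h(B'_c)<h(B)$. By Lemma \ref{lem:generic} applied to $\O_{E,c}$, the
completion of $\O_{X',c}(v_1,\ldots,v_m)$ is a four-dimensional cDV ring. Base
change to it preserves admissibility and $h$. This contradicts minimality, so
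$\G=0$.

Now $H^1(E,B'(-iE)|_E)=0$ for all $i\ge-1$. Serre vanishing and descending
induction give $H^1(X',B'(E))=0$. Tensoring the Koszul sequence
$0\to\O(E)\to\O^{\oplus2}\to\O(-E)\to0$ with $B'$ and taking sections yields
\[
0\longrightarrow B\longrightarrow B^{\oplus2}
\xrightarrow{\ (t_1\ t_2)\ }\Gamma(B'(-E))\longrightarrow0.
\]
Hence $t_1,t_2$ is a regular sequence on $B$, and $B/\t B$ embeds in
$\Gamma(B'|_E)=B_0$. Since $B_0$ is torsionfree over $R_0$, we obtain
$\depth B\ge3$. This contradicts $h(B)>0$.

\emph{Dimension at least five.}
The finitely many nonmaximal primes $\q$ of height at least four with
$\depth B_\q=2$ are singular, so none of them contains $\t$. Choose
$t\in\t\setminus\m\t$ outside all of them. Then $R/tR$ is cDV, and the module
$\bar B$ of Lemma \ref{lem:section} has depth at least $d-2\ge3$ by induction.

A minimal prime $\q$ of the support of $\bar B/(B/tB)$ contains $t$, has height
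at least four in $R$, and satisfies $\depth B_\q=2$. Thus this quotient has
finite length, and $H^2_\m(B/tB)=H^2_\m(\bar B)=0$. So $t$ acts surjectively on
the finite-length module $H^2_\m(B)$, which must vanish. Therefore
$\depth B/tB\ge2$, which forces $B/tB=\bar B$. Hence $\depth B\ge d-1$.
\end{proof}

\part{Crepant models and the classification of modifying modules}
\label{part:models}

In this part $R$ is cDV, and we fix a regular sequence as in \eqref{eq:cdv}.

\section{The Auslander--McKay correspondence}

\subsection{Blowups of modifying generators}
We compare the blowup of a modifying generator with that of its surface section.
The first step follows the moduli reconstruction of Bridgeland \cite{Bri} and
Karmazyn \cite{Kar}. Blowups of modules in deformations of rational surface
singularities were studied by Gustavsen--Ile \cite{GI}.

\begin{Thm}\label{thm:blowup}
Let $M$ be a basic modifying generator and put $Y:=\Bl_MX$. Then $Y\in\Crep(R)$
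and $M_Y\cong M$. Moreover, $t_1,\ldots,t_{d-2}$ is a regular sequence on $Y$
along the closed fibre, and $Y\times_RR_0\in\Crep(R_0)$.
\end{Thm}
\begin{proof}
The generator $M$ is CM, so $M_0=M/\t M$. By \eqref{eq:end} and Lemma
\ref{lem:surface}, $M_0=M_{Y_0}$ for some $Y_0\in\Crep(R_0)$. Put
$\P:=\P_{Y_0}$, $\Lambda_0:=\End(M_0)=\End(M)\otimes R_0$ and $r:=\rk M$. Let
$e\in\Lambda_0$ be the idempotent of the summand $R_0$, so that $M_0=\Lambda_0e$.

The blowup $Y$ is the closure of the generic point in the Grassmannian of
rank-$r$ quotients of $M$. Its universal quotient $\V$ is the strict transform of
$M$, and carries an action of $\End M$. Both $Y_0$ and $Z:=Y\times_RR_0$ are
closed subschemes of the Grassmannian of $M_0$. We have $Y_0\subseteq Z$, because
$M$ is free at the prime $\t$.

\emph{The surface section.}
We show that $Z=Y_0$. It suffices to prove that $\Spec A\to Z$ factors through
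$Y_0$ for each $A=\O_{Z,z}/\m_z^i$, where $z$ is a closed point. Put
$L:=\V\otimes A$. This is a finite-length $\Lambda_0$-module with a commuting
action of $A$, and
\[
eL=A,\qquad L=\Lambda_0eL,\qquad \ell_R(L)=r\,\ell_R(eL).
\]
The tilting bundle $\P^\vee$ gives $L=\mathbb R\Gamma(\P\otimes\F)$ for a complex
$\F$ supported on the closed fibre of $Y_0$. The ring $A$ acts on $\F$. By
\cite[Proposition 1.9]{Tom}, $\F$ has only two cohomology sheaves $\F^{-1}$ and
$\F^0$, with $H^0(\P\otimes\F^{-1})=0=H^1(\P\otimes\F^0)$. There is an exact
sequence
\[
0\longrightarrow H^1(\P\otimes\F^{-1})\longrightarrow L\longrightarrow
H^0(\P\otimes\F^0)\longrightarrow0.
\]

First let $A$ be a field. Multiplying by $e$ shows that $H^1(\F^{-1})=0$ or
$H^0(\F^0)=0$. In the first case, global generation of $\P$ gives
$H^1(\P\otimes\F^{-1})=0$, so $\F^{-1}=0$. In the second case, $L=\Lambda_0eL$
gives $H^0(\P\otimes\F^0)=0$, so $\F^0=0$. Thus $\F$ is a shifted sheaf, and
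$\chi(\P\otimes\F)=r\chi(\F)$. Since $\det\P$ is ample, Riemann--Roch
\cite[Lemma 2.5]{Tom} shows that it has finite support. As $\F^{-1}$ has no
sections, $\F$ is a finite-length sheaf in degree zero.

For general $A$, the module $L$ is filtered by copies of
$L\otimes_A(A/\m_A)$. So $\F$ is again a finite-length sheaf. Since
$\Gamma(\F)=A$ is an indecomposable $A$-module, $\F$ is supported at one point
$y$. The action of $\O_{Y_0,y}$ gives an $R_0$-algebra map
$\O_{Y_0,y}\to\End_A(A)=A$. It identifies $L$ with $\P_y\otimes A$ as a quotient
of $M_0\otimes A$. This is the required factorization.

\emph{Singularities and crepancy.}
Let $\O$ be the local ring of $Y$ at a closed point. Then $\O/\t\O$ is a normal
Gorenstein domain of dimension two, and the localization of $\O$ at the prime
$\t\O$ is the regular ring $R_\t$. Choose $x_1,x_2\in\O$ lifting parameters of
$\O/\t\O$. The associativity formula for multiplicities \cite[(24.7)]{Nag} gives
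\[
\operatorname{mult}\bigl((\t,x_1,x_2),\O\bigr)
=\operatorname{mult}\bigl((x_1,x_2),\O/\t\O\bigr)
=\ell\bigl(\O/(\t,x_1,x_2)\bigr).
\]
Hence $\O$ is Cohen--Macaulay and the $t_i$ form a regular sequence. It follows
that $Y$ is normal and Gorenstein.

The closed fibre of $Y$ is that of $Y_0$, so $H^1(Y,-)$ is right exact. By
Nakayama's lemma, the vanishing of $H^1(\O_{Y_0})$ and $H^1(\P^\vee)$ gives that
of $H^1(\O_Y)$ and $H^1(\V^\vee)$. In particular,
$\mathbb R\pi_*\O_Y=\O_X$. For such morphisms, line bundles are determined by
their restrictions to the closed fibre \cite[Lemma 1.5]{Tom}. Adjunction gives
$\omega_Y|_{Y_0}\cong\O_{Y_0}$, so $\omega_Y\cong\O_Y$ and $Y\in\Crep(R)$.
Finally, (T1) gives $\add\V=\add\P_Y$, and $\pi_*\V=M$ by reflexivity. Thus
$M_Y\cong M$.
\end{proof}

Together with (T1), this proves the equivalence in Theorem \ref{intro:am}. In
particular, $Y$ is maximal exactly when $M_Y$ is MM. By Corollary
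\ref{cor:finite}, every model is dominated by a maximal one.

\subsection{The dimension of the fibres}
For a normal integral projective birational model $Z$ of $X$, the trivialization
$\omega_X=\O_X$ embeds $\omega_Z$ in the function field. If $\omega_Z$ is
trivial, then $\omega_Z=\O_Z$ under this embedding \cite[Remark 5.2]{Tom}. The
next lemma is an elementary form of inversion of adjunction. It shows that the
fibre condition in $\Crep(R)$ is redundant.

\begin{Lem}\label{lem:fibres}
If $\omega_Z\subseteq\O_Z$, then $\omega_Z=\O_Z$ and the closed fibre of $Z$ has
dimension at most one.
\end{Lem}
\begin{proof}
We use induction on $d$. For $d=2$, the assertion holds because Du Val
singularities are canonical. Let $d>2$, and let $D\subset Z$ be the divisor of
$t:=t_1$. Let $Z_1$ be its component dominating $\Spec R/tR$, with normalization
$\nu\colon Z'\to Z_1$.

Let $z\in Z_1$ have codimension at most two in $Z$. Then $Z$ is Cohen--Macaulay
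at $z$. Trace and adjunction give maps of stalks at $z$
\[
\nu_*\omega_{Z'}\longrightarrow\omega_D=\omega_Z/t\omega_Z\longrightarrow\O_D
\longrightarrow\nu_*\O_{Z'},
\]
whose composite is the embedding into the function field. Thus
$\omega_{Z'}\subseteq\O_{Z'}$, and equality holds by induction. The last map is
therefore a split surjection out of a local ring, hence an isomorphism. The
middle map is then surjective. So at every such $z$ the divisor $D$ is
irreducible and $\omega_Z=\O_Z$.

Suppose that $Z_1$ meets the union of the other components of $D$, and let $z$ be
a generic point of the intersection. It has codimension at least three in $Z$,
and the punctured spectrum of $\O_{D,z}$ is disconnected. This contradicts
Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2} for the complete
domain $\widehat\O_{Z,z}$. Every component of $D$ meets the connected closed
fibre, so $D=Z_1$ as sets. The closed fibre of $Z$ is thus the image of that of
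$Z'$, and has dimension at most one. Finally, a prime divisor along which
$\omega_Z\ne\O_Z$ would meet $D$ in a point of codimension at most two, which we
have excluded.
\end{proof}

\subsection{Singularities of maximal models}
The following proposition completes the proof of Theorem \ref{intro:am}.

\begin{Prop}\label{prop:maximal}
A maximal model $Y$ is locally factorial and regular in codimension two.
\end{Prop}
\begin{proof}
Let $\I$ be the ideal of a prime divisor, or of the closure of a singular point
of codimension two. Choose an exact sequence $0\to\K\to\V\to\I\to0$ with $\V$ a
vector bundle, and put $Y':=\Bl_{\O_Y\oplus\K}Y$.

Let $y\in Y$ be a closed point and put $A:=\widehat\O_{Y,y}$. The surface
$Y\times_RR_0$ has rational singularities \cite[Proposition 1.2]{Lip69}, so $A$
is cDV by Theorem \ref{thm:blowup}. Proposition \ref{prop:approx}(1), (2) and
flat base change make $\I_yA$ admissible with $M=A$. By Theorem \ref{thm:depth}
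and Proposition \ref{prop:approx}(3), the module $A\oplus(\K_y\otimes A)$ is
modifying. Its blowup is $Y'\times_Y\Spec A$, and equals the blowup of its basic
representative. It therefore belongs to $\Crep(A)$.

By faithfully flat descent, $Y'$ is normal and Gorenstein with
$\omega_{Y'}=\O_{Y'}$. Lemma \ref{lem:fibres} gives $Y'\in\Crep(R)$, so $Y'=Y$.
Thus $\K$ is locally free. In the divisorial case,
$\I\cong\det\V\otimes(\det\K)^{-1}$ is invertible. In the other case, the residue
field of the singular point has finite projective dimension, which is impossible.
\end{proof}

\section{Reflexive pushforward on a maximal model}

Fix a maximal model $\pi\colon Y\to X$, and put $M:=M_Y$ and $K_0:=K_0(\per Y)$.
Retain $\p_j$, $Y_j$, $\D$ and $\ind$ from the introduction, and put
$A_j:=\widehat{R_{\p_j}}$. By Proposition \ref{prop:maximal}, $Y_j$ is a regular
crepant model of $A_j$. Hence $A_j$ is Du Val and $Y_j$ is its minimal
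resolution. Over the other primes of height at most two, $\pi$ is an isomorphism.
By (T1), $\add(\P_Y|_{Y_j})=\add\P_{Y_j}$. We write $\theta_j$ for the
restriction of a class $\theta$ to $Y_j$.

\subsection{Classification by the index}
The next proof follows the three-dimensional argument of
\cite[Proposition 5.9]{Tom}. Theorem \ref{thm:depth} supplies the two-term
resolutions on which it depends.

\begin{Thm}\label{thm:index}
The map $\ind$ is a bijection from the isomorphism classes of nonzero modifying
modules onto $K_0\cap\D$. Its inverse is $\theta\mapsto\Psi(U_\theta)$.
\end{Thm}
\begin{proof}
Let $N\ne0$ be modifying. Choose a presentation of $\Hom(M,N)$,
\[
0\longrightarrow M^1\xrightarrow{\ \iota\ }M^0\longrightarrow N\longrightarrow0;
\]
the last map is surjective since $M$ is a generator. By Theorem \ref{thm:depth}
and Proposition \ref{prop:approx}, $\iota$ is rigid and $M\oplus M^1$ is
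modifying. As $M$ is MM, we have $M^1\in\add M$. By (T2), $\iota$ comes from a
map $\P^1\to\P^0$ in $\add\P_Y$.

At a prime of height at most two, $N$ lies locally in $\add M$ by Lemma
\ref{lem:surface}, so $\iota$ splits. Over a neighbourhood of that prime, the
cokernel of $\P^1\to\P^0$ is a summand of $\P^0$ with sections $N$. It is
globally generated, hence equals $N^\dagger$. The preimages of these
neighbourhoods contain every point of $Y$ of codimension one, because the fibres
have dimension at most one. Therefore
\begin{equation}\label{eq:index}
\ind N=[\P^0]-[\P^1],\qquad
(\ind N)_j=[N^\dagger|_{Y_j}]\in C(\P_{Y_j}).
\end{equation}
In particular, $\ind N\in\D$.

Suppose that $\ind N=\ind N'$. By (T3) and \eqref{eq:index}, we can add identity
summands to the two presentations so that they have the same source and target.
Lemma \ref{lem:orbit} then gives $N\cong N'$.

Finally, let $\theta\in K_0\cap\D$ and put $U:=U_\theta$. The bundle $U|_{Y_j}$
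is pretilting with class in $C(\P_{Y_j})$, so it lies in $\add\P_{Y_j}$ by (T3).
Near each prime of height at most two, $\pi_*U$ is therefore reflexive and
generates $U$. Thus $U$ and $\Psi(U)^\dagger$ agree in codimension one, and
$\ind\Psi(U)=\theta$.
\end{proof}

\begin{Cor}[Realization]\label{cor:realize}
The map $\Psi\colon\ptilt Y\to\modif R$ is surjective, and
$\Psi^{-1}(\MM R)=\tilt Y$. A basic modifying module is MM exactly when it has as
many summands as $M$.
\end{Cor}
\begin{proof}
Theorem \ref{thm:index} and (T2) give surjectivity and preservation of the number
of summands. By (T3), every basic modifying module is then a summand of $\Psi(\E)$
for some $\E\in\tilt Y$, and all tilting bundles have as many summands as $\P_Y$.
\end{proof}

\subsection{Affine Weyl groups and fibres}
We first treat the surfaces $Y_j$, whose residue fields can be arbitrary.

\begin{Lem}\label{lem:weyl}
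There is a group $W_j$ of rank-preserving automorphisms of $K_0(\per Y_j)$ with
the following properties.
\begin{enumerate}
\item On the real classes of rank one, it acts as an irreducible affine Weyl
group whose alcoves are the slices of the tilting cones.
\item One has $\Psi(U_{w\theta})\cong\Psi(U_\theta)$ for $w\in W_j$ and
$\rk\theta>0$.
\end{enumerate}
\end{Lem}
\begin{proof}
Write $\P:=\P_{Y_j}=\bigoplus_{i=0}^m\P_i$ and $G_i:=\Psi(\P_i)$. By Lemma
\ref{lem:surface} and (T2), the summands of any basic tilting bundle $\E$ have a
unique indexing with $\Psi(\E_i)\cong G_i$. Define an automorphism $w_\E$ by
$w_\E[\P_i]=[\E_i]$.

Let $\E'$ be the mutation of $\E$ at $\E_i$. By (T2), $\Psi$ takes the second map
of the exchange sequence to the minimal right
$\add(\bigoplus_{l\ne i}G_l)$-approximation of $G_i$. This holds for either
orientation of the sequence. Consequently
\[
[\E_i]+[\E_i']=\sum_{l\ne i}b_{il}[\E_l],
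\]
with $b_{il}$ independent of $\E$. Thus $w_{\E'}=w_\E s_i$, where $s_i$ is the
involution fixing $[\P_l]$ for $l\ne i$ and sending $[\P_i]$ to
$\sum_lb_{il}[\P_l]-[\P_i]$. By mutation connectivity, the $w_\E$ form the group
$W_j$ generated by the $s_i$. It permutes the tilting cones simply transitively
and preserves the indexing of their rays. This proves (2).

For an exceptional divisor $D$, the element $w_{\P(D)}$ acts on the rank-one
slice as translation by $D$. These translations form a full lattice, by negative
definiteness of the intersection form. The slices of the tilting cones have equal
volumes and disjoint interiors, so this lattice has finite index in $W_j$. Hence
$W_j$ is a discrete group of isometries for some Euclidean metric. It is
generated by the reflections in the walls of a simplex that is a fundamental
domain. Assertion (1) follows from \cite[V, \S3 and VI, \S2]{Bou}.
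\end{proof}

The exceptional prime divisors of $\pi$ correspond bijectively to the exceptional
curves of the $Y_j$. They are Cartier by Proposition \ref{prop:maximal}. Let
$L_j\subseteq\Pic Y$ be generated by those over $\p_j$. Then
\[
L:=\ker(\Pic Y\to\Cl R)=\bigoplus_jL_j.
\]
Restriction to $Y_j$ identifies $L_j$ with $\ker(\Pic Y_j\to\Cl A_j)$, and kills
the other summands. By Lemma \ref{lem:weyl}(2), $w\xi-\xi$ lies in this kernel
for all $w\in W_j$ and $\xi\in K_0(\per Y_j)$. So $\Gamma:=\prod_jW_j$ acts on
$K_0$ by
\[
\gamma\theta:=\theta+\sum_j(\gamma_j\theta_j-\theta_j),
\]
and $(\gamma\theta)_j=\gamma_j\theta_j$. A closed alcove is a strict fundamental
domain for $W_j$. Hence every orbit $\Gamma\theta$ of positive rank meets $\D$ in
exactly one point $\theta^+$.

\begin{Thm}[Fibres of pushforward]\label{thm:fibres}
For $\theta\in K_0$ of positive rank, $\ind\Psi(U_\theta)=\theta^+$. The rule
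$\gamma\cdot U_\theta:=U_{\gamma\theta}$, with $\gamma\cdot0:=0$, defines an
action on $\ptilt Y$ whose orbits are the fibres of $\Psi$. It is free on
$\tilt Y$, and $\gamma C(\E)=C(\gamma\cdot\E)$ for $\E\in\tilt Y$.
\end{Thm}
\begin{proof}
Put $N:=\Psi(U_\theta)$. The classes $\ind N$ and $\theta^+$ have the same rank
and the same image in $\Cl R$, so their difference lies in $L$. By flat base
change and Lemma \ref{lem:weyl}(2), $N\otimes A_j$ is the pushforward of the
bundle in $\add\P_{Y_j}$ of class $\theta_j^+$. This bundle is therefore
$N^\dagger|_{Y_j}$, and \eqref{eq:index} gives $(\ind N)_j=\theta_j^+$. Since $L$
injects into $\bigoplus_j\Pic Y_j$, we obtain $\ind N=\theta^+$.

By Theorem \ref{thm:index}, two nonzero pretilting bundles thus have isomorphic
pushforwards exactly when their classes lie in one orbit. By (T2), the action
preserves basicness and the number of summands.

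Let $\E\in\tilt Y$. Each $\E|_{Y_j}$ is tilting, so $[\E]_j$ lies in the interior
of a tilting cone. Its stabilizer in $W_j$ is trivial, which proves freeness. The
restrictions of all summands $\E_i$ lie in that same cone. So there is one
$\delta\in\Gamma$ with $\delta[\E_i]=\ind\Psi(\E_i)$ for every $i$. Choose
$\delta'$ in the same way for $\E':=\gamma\cdot\E$, indexed so that
$\Psi(\E_i')\cong\Psi(\E_i)$. Then $[\E_i']=\delta'^{-1}\delta[\E_i]$. Summing
over $i$ and using freeness gives $\delta'^{-1}\delta=\gamma$.
\end{proof}

\subsection{Mutation and derived equivalences}

\begin{proof}[Proof of Theorem \ref{intro:class}]
Parts (1) and (2) follow from Theorem \ref{thm:index}, Corollary
\ref{cor:realize} and Theorem \ref{thm:fibres}. For (3), let $U\ne0$ be basic
pretilting and lacking one summand. Let $\mu^\pm$ be the right and left
Iyama--Wemyss mutations that keep $\Psi(U)$. They are mutually inverse up to
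additive closure, and they take a modifying module to a modifying module with a
derived equivalent endomorphism algebra \cite[Section 6]{IW}. In particular, they
preserve the number of summands, and so permute the basic MM modules containing
$\Psi(U)$.

By Theorem \ref{thm:index}, these modules correspond to distinct tilting cones
with a common facet. There are at most two of them, so $\mu^+=\mu^-$. By
\cite[Lemma 5.8]{Tom}, one of $\mu^\pm$ takes the pushforward of a given tilting
completion of $U$ to that of the other completion. Hence both do. Connectivity
follows from Corollaries \ref{cor:finite} and \ref{cor:realize}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:derived}]
Let $Y$ be any maximal model. By Corollary \ref{cor:realize} and (T2), every MMA
is Morita equivalent to $\End\E$ for some $\E\in\tilt Y$. Thus (T5) gives all the
derived equivalences. It also shows that an MMA has finite global dimension
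exactly when $Y$ is regular.

Every NCCR is an MMA \cite[Proposition 4.5]{IW}. So if an NCCR exists, then all
maximal models are regular and all MMAs are NCCRs. Conversely, a projective
crepant resolution $Z$ belongs to $\Crep(R)$ by Lemma \ref{lem:fibres}. Then
$\End(M_Z)$ is an NCCR by (T5). Hence $M_Z$ is MM and $Z$ is maximal.
\end{proof}

\begin{Rem}[Chambers and type $A$]\label{rem:chambers}
By Theorem \ref{thm:blowup}, the closed fibre of $Y$ is that of a crepant partial
resolution of $R_0$. Let $k$ be algebraically closed, let $\Delta$ be the Dynkin
diagram of a singular $R_0$, and let $J\subseteq\Delta$ index the contracted
curves. The surface case of the proof of \cite[Corollary 4.17]{Tom} uses no
coefficient field, and gives $\tilt Y\cong\operatorname{Cham}(\widetilde\Delta,J)$.
Hence
\[
\operatorname{Cham}(\widetilde\Delta,J)/\Gamma\cong\MM R.
\]
For $uv=\prod_\alpha p_\alpha^{a_\alpha}$, the $\p_j$ are the primes
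$(u,v,p_\alpha)$ with $a_\alpha>1$. The corresponding groups $W_j$ are the affine
Weyl groups of type $A_{a_\alpha-1}$, in agreement with \cite[Theorem 9.5]{Tom}.
\end{Rem}

\begin{Ex}[Sharpness]\label{ex:sharp}
Over $k[[x,y,z,w,s_1,\ldots,s_{d-3}]]/(xy-zw)$, the rank-one reflexive module
$(x,z)^2$ is modifying and has depth $d-1$. So Theorem \ref{intro:depth} is
optimal for every $d\ge3$.

Next let $R=\mathbb C[[x_{ij}]]/(\det(x_{ij}))$ for a generic $3\times3$ matrix,
with cokernel $N$. A general surface section is the cone over a smooth plane
cubic. The modules $N$ and $N^*$ are CM of rank one, so $R\oplus N$ is a
modifying generator. Its blowup has closed fibre $\mathbb P^2$. Thus Theorem
\ref{intro:am} fails if the Du Val section is replaced by a simple elliptic one.
\end{Ex}

\end{document}
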